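\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fil}{\mathrm{Fil}}

\title{Enumerating curves with good reduction outside a finite set of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field, let $S$ be a finite set of primes of $k$, and let $N$ be, up to a constant, the product of their norms. We prove that at most $N^{O(\log\log N)}$ curves over $k$ of a given genus $g\geq 2$ have good reduction outside $S$. For curves whose Jacobian has rational $\ell$-torsion, we obtain the bound $(\log N)^{O(|S|+1)}$, which is at most polynomial in $N$. Comparable bounds were previously available only for special families, such as hyperelliptic curves. The proof combines the recently established zero-free half-plane for Hecke $L$-functions with a finiteness theorem over $p$-adic fields that is uniform in $p$, and it makes no use of height bounds.
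\end{abstract}

\maketitle

\section{Introduction}

Given a number field $k$, a finite set $S$ of primes of $k$, and an integer $g\geq 2$, let
\[
\mathcal{C}_g(k,S):=\{C/k \text{ of genus } g : C \text{ has good reduction outside } S\}/\simeq_k,
\]
where curves are smooth, projective, and geometrically connected. Shafarevich conjectured that this set is finite, and Faltings \cite{Faltings} proved it. We are concerned with how large it can be. The natural parameter is
\[
N:=16\,|\Disc(k)|\prod_{\mathfrak{p}\in S}|\mathfrak{p}|,
\]
where $|\mathfrak{p}|$ is the norm of $\mathfrak{p}$ and the factor $16$ ensures that $\log\log N\geq 1$.

Faltings's argument bounds the number of isogeny classes in which the Jacobians can lie; see \cite{DeligneRep}. It does not bound the number of curves in terms of $N$. The known estimates for the size of an isogeny class \cite{MW} involve the Faltings height, and to bound this height in terms of $N$ is the effective Shafarevich conjecture, which is open. For general $g$, we know of no bound on $\#\mathcal{C}_g(k,S)$ in the literature that is explicit in $S$. Our first theorem gives one that is nearly polynomial.

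\begin{theorem}\label{thm:main}
For all $g\geq 2$ and $d\geq 1$ there is a constant $c=c(g,d)$ such that
\[
\#\mathcal{C}_g(k,S)\leq N^{c\log\log N}
\]
for every number field $k$ of degree $d$ and every finite set $S$ of primes of $k$.
\end{theorem}

In the presence of a level structure, we reach a polynomial bound. For a prime $\ell$, let $\mathcal{C}_g(k,S;\ell)$ consist of the curves in $\mathcal{C}_g(k,S)$ whose Jacobian has all of its $\ell$-torsion defined over $k$. Let $r_\ell(k)$ denote the $\ell$-rank of the class group of $k$.

\begin{theorem}\label{thm:level}
For all $g\geq 2$, $d\geq 1$, and primes $\ell$ there is a constant $c=c(g,d,\ell)$ such that
\[
\#\mathcal{C}_g(k,S;\ell)\leq (\log N)^{c\,(|S|+r_\ell(k)+1)}
\]
for every number field $k$ of degree $d$ and every $S$. In particular, $\#\mathcal{C}_g(k,S;\ell)\leq N^{c'}$ for some $c'=c'(g,k,\ell)$.
\end{theorem}

Thus, over a fixed number field, the $S$-integral points on the moduli space of curves with level $\ell$ structure are at most polynomial in number, and at most polylogarithmic if $|S|$ is bounded. An exponential dependence on $|S|$ cannot be avoided in general, as is shown for $\ell=2$ by the quadratic twists of a hyperelliptic curve with rational Weierstrass points.

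The model for these results is Evertse's bound on the number of solutions of the $S$-unit equation \cite{Evertse}. It leads to a polynomial bound for hyperelliptic curves \cite[\S 3]{vK}, whose branch points have cross-ratios that are units away from $2$ and $S$. Polynomial bounds for elliptic curves are in work of Brumer and Silverman \cite{BS}, and unit equations also give effective height bounds for cyclic covers of $\mathbb{P}^1$ of prime degree \cite{dJR,vK}. No reduction to unit equations is known for a general curve of large genus. Over function fields, where heights can be bounded, there are uniform estimates due to Caporaso \cite{Caporaso} and Heier \cite{Heier}.

Theorem \ref{thm:main} also lets us order all curves of genus $g$ by their bad primes.

\begin{corollary}
For any $X\geq 16$, there are at most $X^{O_{g,k}(\log\log X)}$ curves of genus $g$ over $k$ for which the product of the norms of the primes of bad reduction is at most $X$.
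\end{corollary}
\begin{proof}
There are $O_k(X)$ possible sets of bad primes. Apply Theorem \ref{thm:main} to each.
\end{proof}

We avoid heights by replacing the Jacobian with a larger abelian variety, whose isogeny class nearly determines the curve. Let $C$ have Jacobian $J$, map $C$ to $J$ by $x\mapsto (2g-2)x-K_C$, and let $C_n\to C$ be the pullback of multiplication by $\ell^n$. We set $A_n(C):=\mathrm{Pic}^0(C_n)$. Most of the paper is devoted to the following local statement.

\begin{theorem}\label{thm:local}
For all $g\geq 2$, $d\geq 1$, and primes $\ell$ there are integers $n$ and $c$ with the following property. Let $p>c$ be a prime with $p\equiv 1+\ell^2\pmod{\ell^3}$, and let $K/\Q_p$ be unramified of degree at most $d$. Let $C_0$ be a curve of genus $g$ over the residue field of $K$, and let $A$ be an abelian variety over $K$. Then the curves $C/K$ that have good reduction isomorphic to $C_0$, and for which $A_n(C)$ is isogenous to $A$ over $K$, fall into at most $c$ isomorphism classes over $\overline{K}$.
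\end{theorem}

It is essential that $n$ and $c$ are independent of $p$, since $p$ must be chosen outside $S$.

The proof uses an idea of Lawrence and Venkatesh \cite{LV}: isogenous fibers of a family have $p$-adic periods in one orbit of the centralizer of Frobenius, and this centralizer is small when Frobenius permutes pieces of the cohomology in long cycles. Like them, we use the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. Their method requires large monodromy, which we do not know on an arbitrary subvariety of the moduli space. Our substitute is Theorem \ref{thm:arc}, which is proved by studying a singularity at the trivial character. A compactness argument then makes the result uniform in $p$. We note that Jacobians of abelian covers were used by Tamagawa \cite{Tamagawa} to prove a finiteness theorem for curves over finite fields.

\begin{remark}
To count the isogeny classes of the varieties $A_n(C)$, we use the quasi-Riemann hypothesis for Hecke $L$-functions, proved in the recent preprints \cite{CT,Liu} following \cite{OpenAI}. It is stated as Theorem \ref{thm:qrh} and enters only through Lemma \ref{lem:least-prime}. Theorem \ref{thm:local} is independent of it. We do not obtain explicit values for the constants, and our results give no bound on the heights of the curves. See also \S\ref{sec:variants}.
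\end{remark}

\section{A tower of covers and preliminary reductions}\label{sec:tower}

We fix $g\geq 2$ and a prime $\ell$. In this section, we collect the properties of $A_n(C)$ that we need.

The definition of $C_n$ makes sense for a smooth family of curves over any base on which $\ell$ is invertible, and it commutes with base change. The map $C_n\to C$ is a torsor under the finite \'etale group scheme $\Delta_n:=J[\ell^n]$. The fibers of $C_n$ are geometrically disconnected if $\ell\mid 2g-2$, but this causes no harm. In all cases $A_n(C)$ is an abelian scheme of dimension at most $g\ell^{2gn}$ with an action of $\Delta_n$, and its first cohomology is that of $C_n$. In particular, $A_n(C)$ has good reduction at every prime not dividing $\ell$ at which $C$ does.

Suppose that $C$ is defined over $\CC$. For a unitary character $\psi$ of $H_1(C,\Z)$, let $L_\psi$ be the flat line bundle whose sections are the functions on the universal cover with multiplier $\psi$. We have $\Delta_n=H_1(C,\Z/\ell^n\Z)$, and our map $C\to J$ induces multiplication by $2g-2$ on homology. Hence, for a character $\chi$ of $\Delta_n$, the $\chi$-eigenspace of the cohomology of $C_n$ is the cohomology of a rank one local system,
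\begin{equation}\label{eqn:eigenspace}
H^1(C_n,\CC)_\chi\simeq H^1(C,L_\psi),\qquad \psi=\chi^{2g-2}.
\end{equation}
We call $\chi$ \emph{admissible} if $\chi^{2g-2}\neq 1$. In this case, \eqref{eqn:eigenspace} has dimension $2g-2$, and its Hodge subspace $H^0(C,K_C\otimes L_\psi)$ has dimension $g-1$. We regard characters of $\Delta_n$ as characters of $\Delta_{n+1}$, and the map $C_{n+1}\to C_n$ identifies the corresponding eigenspaces.

\begin{lemma}\label{lem:pro-l}
Let $C$ be a curve over a field $L$ of characteristic $0$, and suppose that $J[\ell]$ is rational over $L$. Then the absolute Galois group of $L$ acts on $T_\ell A_n(C)$ through a pro-$\ell$ group.
\end{lemma}
\begin{proof}
The extension $L(J[\ell^n])/L$ is Galois of $\ell$-power degree, so we may assume that $\Delta_n$ is constant. The pushforward of $\FF_\ell$ along $C_n\to C$ is then a successive extension of constant sheaves $\FF_\ell$, since $\Delta_n$ is an $\ell$-group. Every composition factor of $H^1(C_{n,\overline{L}},\FF_\ell)$ therefore occurs in $H^1(C_{\overline{L}},\FF_\ell)$, and so is trivial. Thus the action on $A_n(C)[\ell]$ is unipotent.
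\end{proof}

The next lemma will allow us to assume that isogenies respect the action of $\Delta_n$.

\begin{lemma}\label{lem:equivariant}
Let $K$ be a field of characteristic $0$, let $\Delta$ be a finite group scheme over $K$, and let $A/K$ be an abelian variety. The abelian varieties with an action of $\Delta$ that are isogenous to $A$ fall into at most $2^{|\Delta|\dim A}$ classes under $\Delta$-equivariant isogeny.
\end{lemma}
\begin{proof}
The category of abelian varieties with $\Delta$-action up to isogeny is semisimple. Indeed, Poincar\'e reducibility gives a projector onto any $\Delta$-stable abelian subvariety, and its average over $\Delta(\overline{K})$ is equivariant and defined over $K$. Let $I$ be the abelian variety of maps $\Delta\to A$, with $\Delta$ acting by right translation. If $A'$ carries an action of $\Delta$ and $f\colon A'\to A$ is any isogeny, then $a\mapsto(\delta\mapsto f(\delta a))$ is an equivariant homomorphism $A'\to I$ with finite kernel. So $A'$ is equivariantly isogenous to a product of some of the simple factors of $I$, of which there are at most $\dim I=|\Delta|\dim A$.
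\end{proof}

Finally, we let $\mathcal{M}$ be the moduli scheme of curves of genus $g$ with a basis of $J[3]$. It is smooth and quasi-projective over $\Z[1/3\ell]$, of relative dimension $m:=3g-3$, and it carries a universal curve.

\section{Periods along a complex arc}\label{sec:complex}

Let $\gamma\colon\mathbb{D}\to\mathcal{M}(\CC)$ be a nonconstant holomorphic map from a disc, and let $X_t$ be the curve at $\gamma(t)$. Let $T:=\mathrm{Hom}(H_1(X_t,\Z),\mathrm{U}(1))$, a compact torus of dimension $2g$ that is independent of $t$. For $\psi\in T\setminus\{1\}$, parallel transport identifies the spaces $H^1(X_t,L_\psi)$ with a fixed space $H_\psi$, and the Hodge subspaces define a period map
\[
\Phi_\psi\colon\mathbb{D}\to\mathrm{Gr}(g-1,H_\psi).
\]
For a finite set $\Sigma$ of nontrivial characters of $\ell$-power order, let $\delta(\Sigma)$ be the dimension of the Zariski closure of the image of $(\Phi_\psi)_{\psi\in\Sigma}$ in the product of the Grassmannians. It does not change if we shrink the disc. Our aim in this section is the following.

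\begin{theorem}\label{thm:arc}
Let $F\in\mathrm{Aut}(T[\ell^\infty])\simeq\mathrm{GL}_{2g}(\Z_\ell)$, and suppose that $\det F$ is not a root of unity. Then $\delta(\Sigma)$ is unbounded as $\Sigma$ runs over the orbits of $F$ on $T[\ell^\infty]\setminus\{1\}$.
\end{theorem}

We distinguish the period maps by their speed at a single point. Let $Y\subseteq\mathcal{M}_\CC$ be the Zariski closure of $\gamma(\mathbb{D})$. By Torelli's theorem, the usual period map of the family $X_t$ is nonconstant. We may therefore fix $t_0\in\mathbb{D}$ at which its derivative is nonzero and for which $\gamma(t_0)$ is a smooth point of $Y$. Write $X=X_{t_0}$, and let $\mu$ be a smooth Beltrami differential representing the Kodaira--Spencer class at $t_0$. For $\psi\in T$, define a bilinear form
\[
B_\psi\colon H^0(X,K_X\otimes L_\psi)\times H^0(X,K_X\otimes L_\psi^{-1})\to\CC,\qquad B_\psi(\alpha,\beta):=\int_X\mu\alpha\beta.
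\]
By Griffiths's formula and Serre duality, $B_\psi$ is the derivative of the period map at $t_0$, up to a normalizing constant. In particular, the symmetric form $B_1$ is nonzero. For $\psi\neq 1$, we set
\[
h(\psi):=\|B_\psi\|^2=\sum_{i,j}|B_\psi(\alpha_i,\beta_j)|^2,
\]
where $\{\alpha_i\}$ and $\{\beta_j\}$ are orthonormal bases for the $L^2$ inner products.

\subsection{The singularity at the trivial character}

The limit computed in the next proof is an instance of the derivative complex of Green and Lazarsfeld \cite{GL}.

\begin{lemma}\label{lem:singular}
The function $h$ is real analytic on $T\setminus\{1\}$, and it has no limit as $\psi\to 1$.
\end{lemma}
\begin{proof}
Write $\psi=\exp(2\pi i\int a)$ with $a$ a real harmonic $1$-form on $X$. Division by $\exp(2\pi i\int a)$ identifies $H^0(X,K_X\otimes L_\psi)$ isometrically with the kernel of the operator
\[
D_a\alpha:=\bar\partial\alpha+2\pi i\,a^{0,1}\wedge\alpha
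\]
on forms of type $(1,0)$. The form $B_\psi$ becomes the restriction to $\ker D_a\times\ker D_{-a}$ of a fixed continuous bilinear form on $L^2$. The operators $D_a\colon W^{1,2}\to L^2$ depend affinely on $a$. When $\psi\neq 1$, they are surjective by Serre duality, with kernel of dimension $g-1$. Locally, their kernels therefore have orthonormal bases that are real analytic in $a$. This gives the first claim.

For the second, let $\omega$ be a holomorphic $1$-form of norm $1$, and take $a=s(\omega+\bar\omega)$ with $s$ a small nonzero real number. Integrating the equation $D_a\alpha=0$ over $X$ shows that $\ker D_a$ is orthogonal to $\omega$. By the elliptic estimate for $\bar\partial$, orthonormal bases of $\ker D_a$ stay bounded in $W^{1,2}$ as $s\to 0$. So along a subsequence of any sequence $s\to 0$, they converge in $L^2$ to $g-1$ orthonormal holomorphic forms orthogonal to $\omega$. The same holds for $\ker D_{-a}$. It follows that the limit of $h$ in this direction is
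\[
Q(\omega):=\big\|B_1|_{\omega^\perp\times\omega^\perp}\big\|^2=\|B_1\|^2-2\|B_1(\omega,\cdot)\|^2+|B_1(\omega,\omega)|^2.
\]
Suppose that $Q$ takes a constant value $\lambda$ on the unit sphere. By homogeneity,
\[
|B_1(\omega,\omega)|^2=\|\omega\|^2\left(2\|B_1(\omega,\cdot)\|^2+(\lambda-\|B_1\|^2)\|\omega\|^2\right)
\]
for every holomorphic $\omega$. In orthonormal coordinates, this is an identity of polynomials in $z_1,\dots,z_g,\bar z_1,\dots,\bar z_g$. The polynomial $\|\omega\|^2=\sum z_i\bar z_i$ is irreducible since $g\geq 2$, so it divides $B_1(\omega,\omega)$ or its conjugate. Each of these involves only one of the two sets of variables, so $B_1=0$, contrary to the choice of $t_0$.
\end{proof}

\begin{lemma}\label{lem:many-values}
Let $F$ be as in Theorem \ref{thm:arc}. For every $R\geq 1$, there is an orbit of $F$ on $T[\ell^\infty]\setminus\{1\}$ on which $h$ takes more than $R$ values.
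\end{lemma}
\begin{proof}
Suppose otherwise, and let $\Gamma\subseteq T^{R+1}$ be the closure of the group
\[
\Gamma_0:=\{(\psi,F\psi,\dots,F^R\psi):\psi\in T[\ell^\infty]\}.
\]
Since $\Gamma_0$ is divisible, $\Gamma$ is connected, and it surjects onto each factor. Let $U\subseteq\Gamma$ be the set of points with no coordinate equal to $1$. Its complement is a finite union of closed subgroups of codimension $2g$, so $U$ is connected and dense. The real analytic function $\prod_{i<j}(h(z_i)-h(z_j))$ on $U$ vanishes on the dense subset $\Gamma_0\setminus\{1\}$. Hence there are $i<j$ such that $h(z_i)=h(z_j)$ for all $z\in U$.

Suppose that some $w\in\Gamma$ has $w_i=1$ and $w_j=\sigma\neq 1$. For $z\in U\cap w^{-1}U$, we have $h(z_j)=h(z_i)=h(\sigma z_j)$. These $z_j$ are dense in $T$, so $h(\psi)=h(\sigma\psi)$ whenever $\psi\neq 1,\sigma^{-1}$. Then $h(\psi)\to h(\sigma)$ as $\psi\to 1$, contradicting Lemma \ref{lem:singular}. The same argument applies with $i$ and $j$ exchanged. The image of $\Gamma$ under $z\mapsto(z_i,z_j)$ is therefore the graph of a continuous automorphism of $T$. So $F^{j-i}\in\mathrm{GL}_{2g}(\Z)$, and $(\det F)^{j-i}=\pm1$, a contradiction.
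\end{proof}

\subsection{Monodromy and the proof of Theorem \ref{thm:arc}}

We recall some facts about a polarized variation of $\Z$-Hodge structure on a smooth connected complex variety $Y'$. Let $H$ be its complexified fiber at a base point, and suppose that the Zariski closure $G$ of the monodromy group is connected. Then $\mathfrak{g}:=\mathrm{Lie}\,G_\CC$ is semisimple and is compatible with the Hodge decomposition of $\End(H)$, and the multivalued period map takes values in the $G(\CC)$-orbit $\check{D}$ of the Hodge filtration \cite{Hodge2,Andre}. We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{BT}}]\label{thm:ax}
Let $V\subseteq Y'\times\check{D}$ be an irreducible algebraic subvariety, and let $U$ be an irreducible analytic component of the intersection of $V$ with the graph of the multivalued period map. If the image of $U$ in $Y'$ is Zariski dense, then $\dim V\geq\dim U+\dim\check{D}$.
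\end{theorem}

\begin{lemma}\label{lem:few-values}
For every $b\geq 0$ there is an $R=R(g,b)$ such that $h$ takes at most $R$ values on any finite set $\Sigma\subseteq T[\ell^\infty]\setminus\{1\}$ with $\delta(\Sigma)\leq b$.
\end{lemma}
\begin{proof}
Choose $n$ so that every $\psi\in\Sigma$ is of the form $\chi^{2g-2}$ for a character $\chi$ of $\Delta_n$. Let $Y'$ be a connected finite \'etale cover of the smooth locus of $Y$, over which $\Delta_n$ is constant and the variation $H^1(C_n,\Z)$ has connected algebraic monodromy group $G$. Lift $\gamma$ to $Y'$ near $t_0$, and use $t_0$ as the base point. The lifted arc is Zariski dense in $Y'$. By \eqref{eqn:eigenspace}, $H_\Sigma:=\bigoplus_{\psi\in\Sigma}H_\psi$ is a sum of $G$-stable summands of $H$, compatibly with the Hodge decomposition.

Apply Theorem \ref{thm:ax} with $V$ the Zariski closure of the graph of the period map over the arc, and $U$ a component containing this graph. We obtain $\dim V\geq\dim\check{D}+1$. Since $\dim Y'\leq m$, the Zariski closure of the image of the arc in $\check{D}$ has codimension less than $m$. Let $O$ be the $G(\CC)$-orbit of $(\Phi_\psi(t_0))_{\psi\in\Sigma}$. The natural map $\check{D}\to O$ is equivariant, so its fibers all have the same dimension, and hence
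\begin{equation}\label{eqn:orbit}
\dim O<\delta(\Sigma)+m\leq b+m.
\end{equation}

As the weight is $1$, the tangent space to $\check{D}$ at the base point is $\mathfrak{g}^{-1,1}$, and the tangent space to $O$ is the image of $\mathfrak{g}^{-1,1}$ in $\End(H_\Sigma)$. Let $\theta\in\mathfrak{g}^{-1,1}$ be the derivative of the period map along the arc at $t_0$. Write $\mathfrak{g}=\bigoplus_j\mathfrak{g}_j$ as a sum of simple ideals, and write $\theta=\sum_j\theta_j$ accordingly. The Hodge decomposition is given by the action of a connected group, which must preserve each $\mathfrak{g}_j$. Thus $\theta_j\in\mathfrak{g}^{-1,1}$. Let $\mathcal{J}$ be the set of $j$ for which $\theta_j\neq 0$ and $\mathfrak{g}_j$ acts nontrivially on $H_\Sigma$. The algebra $\bigoplus_{j\in\mathcal{J}}\mathfrak{g}_j$ acts faithfully on $H_\Sigma$, so the $\theta_j$ with $j\in\mathcal{J}$ give independent tangent vectors to $O$. By \eqref{eqn:orbit}, we find $|\mathcal{J}|<b+m$.

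The adjoint $\theta^*$ of $\theta$ for the Hodge metric is $\pm\bar\theta$, which lies in $\mathfrak{g}$. Up to a positive factor independent of $\psi$, the number $h(\psi)$ equals
\[
\mathrm{tr}(\theta^*\theta\mid H_\psi)=\sum_{j\in\mathcal{J}}\iota_j(\psi)\,\kappa_j\big((\theta^*)_j,\theta_j\big),
\]
where $\kappa_j$ is the Killing form of $\mathfrak{g}_j$ and $\iota_j(\psi)\kappa_j$ is the trace form of $\mathfrak{g}_j$ on $H_\psi$. Here we have used that distinct simple ideals are orthogonal for every invariant form. Up to isomorphism, there are only finitely many pairs consisting of a simple complex Lie algebra and a nontrivial representation of dimension $2g-2$. So the numbers $\iota_j(\psi)$ lie in a finite set $\mathcal{I}$ depending only on $g$, and we may take $R=|\mathcal{I}|^{b+m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arc}]
Combine Lemmas \ref{lem:many-values} and \ref{lem:few-values}.
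\end{proof}

\section{Curves with a fixed reduction}\label{sec:local}

In this section, we prove Theorem \ref{thm:local}. We first turn Theorem \ref{thm:arc} into a statement about finitely many Taylor coefficients, which remains true in large characteristic. We then use it to count zeros in a residue disc.

Fix $d\geq 1$, and set $e:=d\,|\mathrm{GL}_{2g}(\FF_3)|$ and $b:=(2g-2)^2$. Fix an integer $D$ with
\begin{equation}\label{eqn:D}
(D+1)^{b+1}>\big((b+1)(g-1)D+1\big)^b.
\end{equation}
We also define
\[
\mathcal{D}:=\{a^{gf}:a\in 1+\ell^2+\ell^3\Z_\ell,\ 1\leq f\leq e\}.
\]
This is a compact subset of $\Z_\ell^\times$. It contains no root of unity, as $1+\ell^2\Z_\ell$ is torsion-free.

\subsection{Passage to positive characteristic}

Let $\mathcal{U}$ be the disjoint union of finitely many affine open sets that cover $\mathcal{M}$, each equipped with an \'etale map to $\mathbb{A}^m$. After a translation, this gives local coordinates $t=(t_1,\dots,t_m)$ vanishing at any given point $x$ of $\mathcal{U}$.

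Let $\chi$ be an admissible character of $\Delta_n$ at $x$. By a \emph{frame} for $\chi$, we mean a basis of the $\chi$-eigenspace of $H^1_{\mathrm{dR}}(C_n)$ at $x$ whose first $g-1$ vectors span the Hodge subspace. In characteristic $0$, a frame extends to a formal basis that is horizontal for the Gauss--Manin connection. In this basis, the Hodge subbundle is the graph of a square matrix $\Phi_\chi(t)$ of size $g-1$, with $\Phi_\chi(0)=0$. Over $\CC$, this matrix converges near $0$, and it expresses the period map of $\chi^{2g-2}$ in a chart of the Grassmannian.

The de Rham cohomology of $C_n$, its Hodge subbundle, and its connection are defined over $\Z[1/3\ell]$. By repeatedly differentiating the equation for a horizontal basis, we see that every partial derivative of $\Phi_\chi$ at $0$ is a regular function on the $\Z[1/3\ell]$-scheme parametrizing $x$, $\chi$, and the frame. In particular, $\Phi_\chi$ modulo $(t)^{n+1}$ makes sense wherever $3\ell\cdot n!$ is invertible.

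Let $\kappa$ be an algebraically closed field in which $3\ell\cdot n!\neq 0$. A \emph{system of level $n$} over $\kappa$ consists of:
\begin{enumerate}[i)]
\item a point $x\in\mathcal{U}(\kappa)$, an identification of the character group of $\Delta_n$ at $x$ with $(\ell^{-n}\Z/\Z)^{2g}$, and a frame for each admissible character;
\item an automorphism $F$ of the character group whose determinant lies in the image of $\mathcal{D}$ modulo $\ell^n$; and
\item for each choice $\tau$ of $b+1$ entries from the matrices $\Phi_\chi$, with all $\chi$ in a single $F$-orbit of admissible characters, a nonzero polynomial $P_\tau$ over $\kappa$ in $b+1$ variables, of degree at most $D$ in each.
\end{enumerate}
Let $G_\tau\in\kappa[t]/(t)^{n+1}$ be the result of substituting the entries $\tau$ into $P_\tau$. We call the system \emph{rigid} if the ideal generated by the $G_\tau$ contains $(t)^n$.

\begin{lemma}\label{lem:rigid}
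There are integers $n$ and $p_0$, depending only on $g$, $d$, and $\ell$, such that every system of level $n$ in characteristic $p>p_0$ is rigid.
\end{lemma}
\begin{proof}
Systems of level $n$ are the geometric points of a scheme of finite type over $\Z[1/(3\ell\cdot n!)]$. Rigidity is an equality between the ranks of two matrices of regular functions, so the systems that are not rigid form a constructible subset. Let $\mathcal{Z}_n$ be its fiber over $\Q$. By Chevalley's theorem, it suffices to show that some $\mathcal{Z}_n$ is empty.

Suppose not. A system of level $n+1$ restricts to one of level $n$, and it is rigid if its restriction is. We thus have maps $\mathcal{Z}_{n+1}\to\mathcal{Z}_n$. In the constructible topology, these are continuous maps of nonempty compact Hausdorff spaces, so the inverse limit is nonempty. The residue fields of a compatible sequence of points form an increasing sequence of countable fields of characteristic $0$, and their union embeds in $\CC$. We obtain compatible systems over $\CC$ of every level, none of them rigid. They determine a point $x\in\mathcal{U}(\CC)$, an automorphism $F$ of $T[\ell^\infty]$ with $\det F\in\mathcal{D}$, and convergent power series $G_\tau\in\CC\{t\}$.

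The ideal generated by all the $G_\tau$ contains no power of $(t)$. For if it did, finitely many $G_\tau$ would generate an ideal containing that power, and the systems of large level would be rigid. By R\"uckert's Nullstellensatz, this ideal defines an analytic germ of positive dimension. Hence there is a nonconstant holomorphic arc $\gamma$ through $x$ on whose germ every $G_\tau$ vanishes.

Along $\gamma$, any $b+1$ entries of the matrices $\Phi_\chi$ from one orbit $\Sigma'$ of admissible characters are algebraically dependent over $\CC$. These entries therefore generate a field of transcendence degree at most $b$. Every orbit $\Sigma$ of $F$ on $T[\ell^\infty]\setminus\{1\}$ is the image of such a $\Sigma'$ under $\chi\mapsto\chi^{2g-2}$. By \eqref{eqn:eigenspace}, it follows that $\delta(\Sigma)\leq b$ for every $\Sigma$. This contradicts Theorem \ref{thm:arc}.
\end{proof}

\subsection{Zeros in a residue disc}

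Let $W:=W(\overline{\FF}_p)$. As in Coleman's version of Chabauty's method \cite{Coleman}, we bound the number of $p$-adic zeros by a multiplicity modulo $p$.

\begin{lemma}\label{lem:zeros}
Let $p>4n+1$, and let $G_1,\dots,G_s\in W[1/p][[t_1,\dots,t_m]]$ have all of their partial derivatives at $0$, including that of order $0$, in $W$. Suppose that the reductions of their truncations generate an ideal of $\overline{\FF}_p[t]/(t)^{n+1}$ containing $(t)^n$. Then they have at most $n^m$ common zeros in $(pW)^m$.
\end{lemma}
\begin{proof}
For each $i\leq m$, there is a $W[t]$-linear combination $E_i$ of $G_1,\dots,G_s$ such that the coefficients of $E_i-t_i^n$ of degree at most $n$ lie in $pW$. Its coefficients of degree $j$ lie in $\frac{1}{j!}W$. Let $\varpi:=p^{1/2n}$ and $\widetilde{E}_i(u):=\varpi^{-n}E_i(\varpi u)$. A coefficient of degree $j$ of $\widetilde{E}_i-u_i^n$ has $p$-adic valuation at least $1/2$ if $j\leq n$, at least $1/2n$ if $n<j<p$, and at least
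\[
\frac{j-n}{2n}-\frac{j}{p-1}\geq j\left(\frac{1}{4n}-\frac{1}{p-1}\right)>0
\]
if $j\geq p$. So $\widetilde{E}_i$ lies in the ring $W[\varpi]\langle u\rangle$ of restricted power series, and $\widetilde{E}_i\equiv u_i^n\pmod{\varpi}$. The quotient of this ring by $(\widetilde{E}_1,\dots,\widetilde{E}_m)$ is $\varpi$-adically complete, so it is generated as a $W[\varpi]$-module by $n^m$ monomials. It therefore admits at most $n^m$ algebra homomorphisms to $W[\varpi]$. Distinct common zeros in $(pW)^m$ give distinct homomorphisms.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Let $n$ and $p_0$ be as in Lemma \ref{lem:rigid}, and suppose that $p>\max\{p_0,4n+1,\ell\}$. After replacing $K$ by an unramified extension of degree at most $e$ over $\Q_p$, we may fix a level $3$ structure on $C_0$. Let $\FF_q$ be the residue field. The level structure lifts to each smooth model with special fiber $C_0$. So the curves to be counted give points of $\mathcal{U}(\mathcal{O}_K)$ with a common reduction, and it suffices to bound the number of these points.

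At all of these points, $\Delta_n$ is the same group scheme, namely the \'etale lift of the one attached to $C_0$. By Lemma \ref{lem:equivariant}, at the cost of a bounded factor, we may restrict to a set $\mathcal{Y}$ of points whose abelian varieties $A_n$ are $\Delta_n$-equivariantly isogenous over $K$. Fix $x\in\mathcal{Y}$, and choose frames at $x$ over $W$. Each $y\in\mathcal{Y}$ is determined by its coordinates $t(y)\in(pW)^m$.

Let $H=\bigoplus_\chi H_\chi$ be the first crystalline cohomology of $A_n(C_0)_{\overline{\FF}_p}$, with $p$ inverted, decomposed under $\Delta_n$. The de Rham cohomology at each $y\in\mathcal{Y}$ is identified with $H$, giving a Hodge subspace $\Fil_y\subseteq H$. These identifications are functorial, and they agree with parallel transport for the Gauss--Manin connection \cite[Chapter V]{Berthelot}; see also \cite[\S 3]{LV}. Thus, for admissible $\chi$, the space $\Fil_y\cap H_\chi$ is the graph of $\Phi_\chi(t(y))$.

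The $q$-power Frobenius endomorphism of $A_n(C_0)$ induces a linear automorphism $\varphi$ of $H$. It maps $H_\chi$ onto $H_{F\chi}$, where $F$ is the transpose of the action of Frobenius on $\Delta_n(\overline{\FF}_p)$. We have $\det F\equiv q^g\pmod{\ell^n}$, and $q^g\in\mathcal{D}$ by our assumption on $p$.

For $y\in\mathcal{Y}$, an equivariant isogeny from the abelian variety at $y$ to the one at $x$ extends over $\mathcal{O}_K$. Its reduction is an equivariant self-isogeny of $A_n(C_0)$ defined over $\FF_q$. This induces an automorphism $u_y$ of $H$ that preserves each $H_\chi$, commutes with $\varphi$, and maps $\Fil_x$ to $\Fil_y$. Let $\chi$ be admissible, and let $w_y$ be the restriction of $u_y$ to $H_\chi$. For every $i\geq 0$, we then have
\begin{equation}\label{eqn:centralizer}
\Fil_y\cap H_{F^i\chi}=\varphi^i w_y\varphi^{-i}\left(\Fil_x\cap H_{F^i\chi}\right).
\end{equation}

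The matrix $w_y$ has $b$ entries, however long the orbit of $\chi$ may be. By \eqref{eqn:centralizer} and Cramer's rule, each entry of $\Phi_{F^i\chi}(t(y))$ is a quotient of two polynomials of degree at most $g-1$ in the entries of $w_y$. These polynomials do not depend on $y$, and the denominator is nonzero at every $w_y$. Consider a choice $\tau$ of $b+1$ such quotients, and the $(D+1)^{b+1}$ monomials in them of degree at most $D$ in each. After clearing denominators, these monomials become polynomials in $b$ variables of degree at most $(b+1)(g-1)D$. By \eqref{eqn:D}, they are linearly dependent. We obtain a nonzero polynomial $P_\tau$, and we scale it to have coefficients in $W$ that are not all divisible by $p$.

The resulting power series $G_\tau$ vanish at $t(y)$ for every $y\in\mathcal{Y}$, and their partial derivatives at $0$ lie in $W$. Reducing $x$, the frames, and the $P_\tau$ modulo $p$ gives, together with $F$, a system of level $n$. It is rigid by Lemma \ref{lem:rigid}. Lemma \ref{lem:zeros} now shows that $|\mathcal{Y}|\leq n^m$, which completes the proof.\qed

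\section{The proof of Theorems \ref{thm:main} and \ref{thm:level}}\label{sec:global}

We now return to a number field $k$. Let $S_\ell$ be the union of $S$ with the primes above $\ell$. If $E/k$ is unramified outside $S_\ell$ and $[E:\Q]$ is bounded, then
\begin{equation}\label{eqn:disc}
\log|\Disc(E)|\ll\log N
\end{equation}
by the standard bound on the different \cite[\S 1]{Serre}. Throughout this section, constants may depend on $g$, on $\ell$, and on bounds for the degrees and dimensions involved, but not otherwise on $k$ or $S$.

\subsection{Congruences between Tate modules}

The following is contained in the main theorem of \cite{Liu}. Cureton and Thorner \cite{CT} had obtained it with $31/32$ in place of $7/8$, which would serve equally well.

\begin{theorem}\label{thm:qrh}
The $L$-function of a Hecke character of finite order over any number field has no zeros with $\mathrm{Re}(s)>7/8$.
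\end{theorem}

We need a standard consequence, whose proof we include. See \cite{FSW} for a full Chebotarev theorem in this setting.

\begin{lemma}\label{lem:least-prime}
Let $E/k$ be Galois and unramified outside $S_\ell$, with $[E:\Q]$ bounded. Every conjugacy class of $\Gal(E/k)$ is the Frobenius class of a prime $\mathfrak{p}\notin S_\ell$ with $|\mathfrak{p}|\ll(\log N)^8$.
\end{lemma}
\begin{proof}
Let $\sigma\in\Gal(E/k)$ and let $k'$ be its fixed field. Fix a smooth function $\phi\geq 0$ supported in $[1,2]$ with integral $1$. Regard each character $\eta$ of $\langle\sigma\rangle$ as a primitive Hecke character of $k'$. By \eqref{eqn:disc}, $L(s,\eta)$ has $O(\log N+\log(|u|+2))$ nontrivial zeros with imaginary part within $1$ of any real number $u$. The explicit formula \cite[Chapter 5]{IK} and Theorem \ref{thm:qrh} therefore give, for $x\geq 2$,
\[
\sum_{\mathfrak{a}}\Lambda(\mathfrak{a})\eta(\mathfrak{a})\phi(|\mathfrak{a}|/x)=\mathbf{1}_{\eta=1}\,x+O(x^{7/8}\log N).
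\]
Higher prime powers and primes of degree greater than $1$ contribute $O(x^{1/2}\log x)$, and primes dividing $\ell N$ contribute $O(\log N)$. Multiply by $\overline{\eta(\sigma)}$, sum over $\eta$, and take $x$ to be a large multiple of $(\log N)^8$. We find a prime of $k'$ of degree $1$ and norm at most $2x$, not dividing $\ell N$, with Frobenius $\sigma$. The prime of $k$ below it has the required properties.
\end{proof}

The next lemma is Faltings's argument \cite{Faltings,DeligneRep}, applied with these small primes.

\begin{lemma}\label{lem:congruence}
Let $a\geq 1$ be bounded. There is an integer $j$ with $\ell^j\ll(\log N)^4$ for which the following holds. Let $A$ and $A'$ be abelian varieties of dimension $a$ over $k$ with good reduction outside $S_\ell$. If the Galois representations $\rho$ and $\rho'$ on their $\ell$-adic Tate modules are isomorphic modulo $\ell^j$, then $A$ and $A'$ are isogenous over $k$.
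\end{lemma}
\begin{proof}
Let $R\subseteq\End(T_\ell A)\times\End(T_\ell A')$ be the $\Z_\ell$-span of the image of $(\rho,\rho')$. It has rank at most $8a^2$, so the homomorphism from the Galois group to $(R/\ell R)^\times$ cuts out an extension of bounded degree that is unramified outside $S_\ell$. By Lemma \ref{lem:least-prime} and Nakayama's lemma, $R$ is spanned by the conjugates of Frobenius elements at primes outside $S_\ell$ of norm $O((\log N)^8)$. At these elements, the traces of $\rho$ and $\rho'$ are integers of size $O((\log N)^4)$, by Weil's bound. They are congruent modulo $\ell^j$, so for a suitable $j$ they are equal. By linearity, $\rho$ and $\rho'$ have the same character. Faltings's semisimplicity and isogeny theorems now show that $A$ and $A'$ are isogenous.
\end{proof}

\subsection{Curves with a fixed division field}

Both main theorems follow from the next one.

\begin{theorem}\label{thm:fixed-field}
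Let $L/k$ be Galois and unramified outside $S_\ell$. The number of $C\in\mathcal{C}_g(k,S)$ for which $J[\ell]$ is rational over $L$ is at most
\[
(\log N)^{c\,(|S|+r_\ell(L)+1)},
\]
where $c$ depends only on $g$, $\ell$, and $[L:\Q]$.
\end{theorem}
\begin{proof}
Let $\Omega$ be the maximal pro-$\ell$ extension of $L$ unramified at the finite primes outside $S_\ell$, and let $\mathcal{G}:=\Gal(\Omega/k)$. By class field theory, the maximal elementary abelian quotient of $\Gal(\Omega/L)$ has rank at most $r_\ell(L)+O(|S|+1)$. By Burnside's basis theorem, $\mathcal{G}$ is therefore topologically generated by $s\ll|S|+r_\ell(L)+1$ elements, where we take $s\geq 1$.

Let $n$ be as in Theorem \ref{thm:local} with $d=[k:\Q]$, and let $C$ be one of the curves to be counted. The variety $A_n(C)$ has bounded dimension $a$ and good reduction outside $S_\ell$. By Lemma \ref{lem:pro-l}, its $\ell$-adic representation factors through $\mathcal{G}$. There are at most $\ell^{4a^2js}$ homomorphisms $\mathcal{G}\to\mathrm{GL}_{2a}(\Z/\ell^j\Z)$. By Lemma \ref{lem:congruence}, the varieties $A_n(C)$ thus lie in at most $(\log N)^{O(s)}$ isogeny classes.

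By the prime number theorem in arithmetic progressions, there is a prime $p\ll\log N$ that satisfies the hypotheses of Theorem \ref{thm:local} and does not divide $N$. Let $\mathfrak{p}$ be a prime of $k$ above $p$. It is unramified and lies outside $S$. A tricanonical curve of genus $g$ is cut out by boundedly many equations of bounded degree, so there are at most $|\mathfrak{p}|^{O(1)}\leq(\log N)^{O(1)}$ possibilities for the reduction of $C$ at $\mathfrak{p}$. Applying Theorem \ref{thm:local} over $k_\mathfrak{p}$ to each reduction and each isogeny class, we find that our curves lie in at most $(\log N)^{O(s)}$ isomorphism classes over $\overline{k}_\mathfrak{p}$, and hence over $\overline{k}$.

It remains to count twists. Let $f\colon C\to C'$ be an isomorphism over $\overline{k}$ between two of our curves. The $\ell^2$-torsion of both Jacobians is rational over $\Omega$. So for $\sigma\in\Gal(\overline{k}/\Omega)$, the automorphism $f^{-1}\circ\sigma(f)$ acts trivially on $J[\ell^2]$. As $\ell^2\geq 3$, it is the identity by Serre's rigidity lemma. Thus $f$ is defined over $\Omega$, and the twists in question are classified by a subset of $H^1(\mathcal{G},\mathrm{Aut}(C_\Omega))$. A cocycle is determined by its values on generators, so this set has at most $(84(g-1))^s$ elements.
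\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
The first claim is the case $L=k$ of Theorem \ref{thm:fixed-field}. For the second, note that $|S|$ is at most $d$ times the number of prime divisors of $N$, so $|S|\ll\log N/\log\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\ell=2$. For $C\in\mathcal{C}_g(k,S)$, the field $L=k(J[2])$ is Galois over $k$ with group contained in $\mathrm{GL}_{2g}(\FF_2)$, and it is unramified outside $S_2$. By \eqref{eqn:disc}, we have $|\Disc(L)|\leq N^{O(1)}$. Lemke Oliver \cite[Theorem 1.4]{LO} shows that $k$ has $O_{d,G}(X^{4/\sqrt{|G|}})$ Galois extensions with group $G$ and absolute discriminant at most $X$. Hence there are $N^{O(1)}$ possibilities for $L$. The class number of $L$ is $O(|\Disc(L)|)$, so $|S|+r_2(L)+1\ll\log N$. By Theorem \ref{thm:fixed-field}, each $L$ accounts for at most $(\log N)^{O(\log N)}=N^{O(\log\log N)}$ curves.
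\end{proof}

\subsection{Variants}\label{sec:variants}

We do not prove a polynomial bound on all of $\mathcal{C}_g(k,S)$. The factor $\log\log N$ in Theorem \ref{thm:main} comes only from the class groups of the division fields. If $r_\ell(L)\ll\log|\Disc(L)|/\log\log|\Disc(L)|$ for one prime $\ell$ and all fields of bounded degree and large discriminant, as suggested by a question of Brumer and Silverman \cite{BS}, then Theorem \ref{thm:fixed-field} gives $\#\mathcal{C}_g(k,S)\leq N^{O(1)}$.

In the other direction, a reader who prefers not to use Theorem \ref{thm:qrh} may use the bound of Lagarias, Montgomery, and Odlyzko \cite{LMO} in Lemma \ref{lem:least-prime}, after enlarging $E$ by a bounded degree so that every prime of $S_\ell$ ramifies. This gives primes of norm $N^{O(1)}$, and Theorem \ref{thm:fixed-field} then holds with the base $\log N$ replaced by $N$.

\end{document}
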